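\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\lto}{\longrightarrow}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\tb}{\bar{\theta}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\begin{center}
{\LARGE Twisted quiver bundles and\\[4pt] optimal Arakelov inequalities\par}
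\vskip 1.5em
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
A variation of Hodge structure on a variety $X$ gives rise to a quiver
bundle twisted by the tangent bundle. We show that the degrees of a
semistable twisted quiver bundle lie in a polytope determined by its
generic fibre. From this we find all the linear inequalities between the
ranks and degrees of semistable systems of Hodge bundles, when $X$ has
dimension $n\geq 2$ and semistable cotangent bundle $\Omega$ of positive
slope: they are those satisfied by semistable graded modules over a
polynomial ring in $n$ variables. We deduce that the top Hodge bundle of
a real variation of weight $k$ has slope at most
$\max\{k/2,\,(k-1)n/(n+1)\}\,\mu(\Omega)$, apart from three pairs $(k,n)$
for which we lose a factor $31/30$. The constant is optimal. When it
exceeds the classical value $k/2$, a canonically polarised manifold on
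which it is attained is a ball quotient.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ and let
$D$ be a simple normal crossing divisor on $X$, possibly empty. Write
$\Omega=\Omega^1_X(\log D)$ and let $T$ be its dual. A \emph{system of
Hodge bundles} of weight $k$ is a graded vector bundle
$E=E^k\oplus\dots\oplus E^0$ with maps
\[
  \phi\colon T\otimes E^p\lto E^{p-1}
\]
through which the local sections of $T$ act as commuting operators. It is
thus a twisted quiver bundle, in the sense of Gothen and King \cite{GK},
for the quiver
\begin{equation}
  \label{eq:chain}
  \underset{0}{\bullet}\longleftarrow\underset{1}{\bullet}
  \longleftarrow\cdots\longleftarrow\underset{k}{\bullet}
\end{equation}
with every arrow twisted by $T$.

The basic examples come from polarised variations of Hodge structure on
$X\setminus D$ with unipotent local monodromy. If the variation is the
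middle cohomology of a family $f$ of smooth projective $k$-folds, then
$E^k$ is the canonical extension of the direct image of the relative
canonical bundle of $f$. Upper bounds for the degrees of the $E^p$ are
known as \emph{Arakelov inequalities}. When $X$ is a curve with
$\deg\Omega\geq0$ and the variation is real, the slope of the top Hodge
bundle satisfies
\begin{equation}
  \label{eq:classical}
  \mu(E^k)\leq\frac{k}{2}\,\mu(\Omega).
\end{equation}
In weight one this goes back to Faltings \cite{Fa} and Deligne \cite{De};
for higher weight see Peters \cite{Pe}, Jost and Zuo \cite{JZ} and the
survey of Viehweg \cite{Vi}. Over a base of higher dimension, Viehweg and
Zuo \cite{VZ} proved \eqref{eq:classical} for $k=1$, under positivity
assumptions which make $\Omega$ semistable, and used it to characterise
certain Shimura varieties.

Our purpose is to let both the weight and the dimension be arbitrary.
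Systems that come from variations of Hodge structure are semistable of
degree zero, by work of Simpson \cite{Si1,Si2}, and we determine which
Arakelov inequalities follow from this. The quiver point of view is
useful because quiver bundles have a whole family of stability
conditions. Only one of these has a meaning in Hodge theory, but one can
move away from it until the bundle either breaks into smaller pieces or
is seen to have a semistable generic fibre.

The results are the following. We first show that the degrees of a
semistable twisted quiver sheaf lie in a polytope built from the
filtrations of its generic fibre (Theorem~\ref{thm:convexity}). For a
system of Hodge bundles the generic fibre is a graded module over a
polynomial ring in $n$ variables, and we obtain a polytope which depends,
up to scale, only on $n$ and the Hodge numbers
(Theorem~\ref{thm:polytope}). We then prove a converse
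(Theorem~\ref{thm:cone}): if $n\geq2$ and $\Omega$ is semistable of
positive slope, then the ranks and degrees of semistable systems of
degree zero span the whole of the resulting closed cone. In particular
this cone is the same for all such $X$ of a given dimension.

Arakelov inequalities thereby become questions about Hilbert functions.
We answer the one concerning $E^k$, and find that for a real variation
\eqref{eq:classical} must be replaced by
\begin{equation}
  \label{eq:main}
  \mu(E^k)\leq\max\Bigl\{\frac k2,\ \frac{(k-1)n}{n+1}\Bigr\}\,
  \mu_{\max}(\Omega)
\end{equation}
(Theorem~\ref{thm:arakelov}). Here $\mu_{\max}(\Omega)$ is the largest
slope of a subsheaf, to be replaced by $0$ if it is negative; nothing is
assumed about the stability of $\Omega$. For every $k$ and $n$ there is a
variation for which \eqref{eq:main} is an equality. So the classical
constant $k/2$ is wrong as soon as $(k-2)(n-1)>2$. In that range we show
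that equality on a canonically polarised manifold forces it to be a ball
quotient (Theorem~\ref{thm:equality}).

Two limitations should be pointed out. The systems constructed in
Theorem~\ref{thm:cone} need not come from variations of Hodge structure,
so the cone spanned by the latter may be smaller. Also, for
$(k,n)=(3,2)$, $(3,3)$ and $(4,2)$ we prove \eqref{eq:main} as it stands
only when $E^k$ is a line bundle, and otherwise with an extra factor
$31/30$. For these three pairs the corresponding inequality is false for
semistable systems (Example~\ref{ex:exceptional}), and we do not know
whether it holds for variations.

We close with some comments on earlier work. The technique of varying a
stability parameter is due to Thaddeus \cite{Th}, and Bradlow,
Garc{\'\i}a-Prada and Gothen \cite{BGG} applied it to holomorphic
triples. On a curve, the ranks and degrees of semistable systems of Hodge
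bundles are known: Garc{\'\i}a-Prada, Heinloth and Schmitt \cite{GHS}
gave necessary conditions, which were shown to be sufficient in
\cite{BGGH}, using an induction across walls related to the one below.
Theorems~\ref{thm:polytope} and~\ref{thm:cone} answer the same question,
up to scaling, in higher dimension. Inequalities for other structure
groups over a curve are given by Biquard, Collier, Garc{\'\i}a-Prada and
Toledo \cite{BCGT}. Over bases of higher dimension, Kov\'acs and Taji
\cite{KT} prove Arakelov inequalities of a different kind, for families
of canonically polarised manifolds.

\section{Degrees of quiver sheaves}
\label{sec:quiver}

In this section we prove the general result on which the rest of the
paper depends. Fix a nef and big divisor $H$ on $X$. For a non-zero
torsion free coherent sheaf $F$, put $\deg F=c_1(F)\cdot H^{n-1}$ and
$\mu(F)=\deg F/\rk F$. Let $\mu_{\max}(F)$ be the largest slope of a
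non-zero subsheaf and $\mu_{\min}(F)$ the smallest slope of a non-zero
torsion free quotient. We use two standard facts, which can be found in
this generality in \cite{GKP}.
\begin{itemize}
\item There is a largest subsheaf $F'\subset F$ of slope $\mu_{\max}(F)$,
  the \emph{maximal destabilising subsheaf}. It is semistable, and $F/F'$
  is either zero or torsion free with $\mu_{\max}(F/F')<\mu_{\max}(F)$.
\item If $M$ is locally free, then
  $\mu_{\min}(M\otimes F)=\mu_{\min}(M)+\mu_{\min}(F)$. In particular,
  tensor products of semistable bundles are semistable.
\end{itemize}

Let $Q$ be a finite quiver with vertices $Q_0$ and arrows $Q_1$, where
the arrow $a$ goes from $ta$ to $ha$. Choose a non-zero vector bundle
$M_a$ for each arrow. By a \emph{$Q$-sheaf} $V$ we shall mean torsion
free coherent sheaves $V_i$, for $i\in Q_0$, together with maps
$\phi_a\colon M_a\otimes V_{ta}\to V_{ha}$. Its \emph{rank vector} is
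$r=(\rk V_i)_{i}$ and we write $|r|=\sum r_i$. For $\alpha\in\RR^{Q_0}$
and $V\neq0$ set
\[
  \mu_\alpha(V)=\frac{1}{|r|}\sum_{i\in Q_0}(\deg V_i+\alpha_ir_i).
\]
As in \cite{AG}, we call $V$ \emph{$\alpha$-semistable} if
$\mu_\alpha(U)\leq\mu_\alpha(V)$ for all non-zero $Q$-subsheaves $U$ of
smaller total rank, and \emph{$\alpha$-stable} if these inequalities are
strict.

The generic fibre $V_K$ of $V$ is a twisted representation of $Q$ in
vector spaces over $K=\CC(X)$. Its subrepresentations correspond to the
saturated $Q$-subsheaves of $V$. Fix $\theta\in\RR^{Q_0}$ and, for a
non-zero dimension vector $e$, put $\tb(e)=\sum\theta_ie_i/|e|$.
Following King \cite{Ki}, a representation of dimension vector $r$ is
\emph{$\theta$-semistable} if $\tb(e)\leq\tb(r)$ whenever $e$ is the
dimension vector of a non-zero subrepresentation.

\begin{definition}
  \label{def:polytope}
  Let $W$ be a non-zero representation of dimension vector $r$. A
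  filtration of $W$ is \emph{admissible} if its factors are
  $\theta$-semistable. If these have dimension vectors $e_1,\dots,e_l$,
  then the \emph{point} of the filtration is
  \[
    \sum_{j=1}^{l}\bigl(\tb(r)-\tb(e_j)\bigr)e_j\in\RR^{Q_0}.
  \]
  The polytope $\Delta(W)$ is the convex hull of the points of all
  admissible filtrations.
\end{definition}

Note that the numbers $\tb(e_j)$ may come in any order. A composition
series is admissible, so $\Delta(W)$ is not empty. If $W$ is
$\theta$-semistable, then $0\in\Delta(W)$.

To allow for the twisting we choose $w\in\RR^{Q_0}$ such that
\begin{equation}
  \label{eq:potential}
  \mu_{\min}(M_a)\geq w_{ha}-w_{ta}\qquad\text{for all $a\in Q_1$.}
\end{equation}
This is always possible when $Q$ has no oriented cycles. The
\emph{reduced degree} of $V$ is the vector $\delta(V)\in\RR^{Q_0}$ given
by
\[
  \delta(V)_i=\deg V_i-\bigl(w_i+\mu_{-w}(V)\bigr)r_i .
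\]

\begin{lemma}
  \label{lem:origin}
  If $V$ is $(-w)$-semistable, then $\delta(V)=0$.
\end{lemma}

\begin{proof}
  Let $s$ be the largest of the numbers $\mu_{\max}(V_i)-w_i$, for
  $V_i\neq0$. Let $U_i$ be the maximal destabilising subsheaf of $V_i$ at
  the vertices where this value is attained, and zero elsewhere. Then
  every non-zero subsheaf of $V_i/U_i$ has slope less than $s+w_i$. If
  $U_{ta}\neq0$, then $\mu_{\min}(M_a\otimes U_{ta})\geq s+w_{ha}$ by
  \eqref{eq:potential}, and so the map
  $M_a\otimes U_{ta}\to V_{ha}/U_{ha}$ vanishes. Thus $U$ is a
  $Q$-subsheaf, and $s=\mu_{-w}(U)\leq\mu_{-w}(V)$. But $\mu_{-w}(V)$ is a
  weighted mean of the numbers $\mu(V_i)-w_i$, none of which exceeds $s$.
  Hence they all equal $\mu_{-w}(V)$.
\end{proof}

\begin{theorem}
  \label{thm:convexity}
  Let $\tau\geq0$ and let $V$ be a $(\tau\theta-w)$-semistable $Q$-sheaf.
  Then
  \[
    \delta(V)\in\tau\,\Delta(V_K).
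  \]
\end{theorem}

\begin{proof}
  We use induction on $|r|$. Write $\Delta=\Delta(V_K)$. For each
  dimension vector $e$ of a proper non-zero subrepresentation of $V_K$,
  choose a saturated $Q$-subsheaf $U_e$ of rank vector $e$ whose total
  degree is maximal. Then $V$ is $(\sigma\theta-w)$-semistable if and
  only if
  \begin{equation}
    \label{eq:walls}
    \mu_{-w}(U_e)-\mu_{-w}(V)\leq\sigma\bigl(\tb(r)-\tb(e)\bigr)
  \end{equation}
  for each of the finitely many $e$. The $\sigma\geq0$ with this property
  form a closed interval $I$, which contains $\tau$.

  We claim that $\delta(V)\in\sigma\Delta$ if $\sigma$ is an end point of
  $I$. For $\sigma=0$ this is Lemma~\ref{lem:origin}. For $\sigma>0$, one
  of the inequalities \eqref{eq:walls} is an equality. Let $U=U_e$ be the
  corresponding subsheaf, and put $U'=V/U$ and $e'=r-e$. Then $U$ and
  $U'$ have the same $(\sigma\theta-w)$-slope as $V$, and hence are both
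  $(\sigma\theta-w)$-semistable. The equality of slopes also gives
  \[
    \delta(V)=\delta(U)+\delta(U')+\sigma z,
  \]
  where $z=(\tb(r)-\tb(e))e+(\tb(r)-\tb(e'))e'$. Now admissible
  filtrations of $U_K$ and $U'_K$, with points $\pi$ and $\pi'$, combine
  to give an admissible filtration of $V_K$ with point $\pi+\pi'+z$.
  Therefore $\Delta(U_K)+\Delta(U'_K)+z\subset\Delta$, and the claim
  follows from the inductive hypothesis.

  If $I=[\sigma_-,\sigma_+]$ is bounded, write
  $\tau=(1-u)\sigma_-+u\sigma_+$ with $0\leq u\leq1$. Since $\Delta$ is
  convex, the claim gives
  \[
    \delta(V)\in(1-u)\sigma_-\Delta+u\sigma_+\Delta=\tau\Delta .
  \]
  If $I=[\sigma_-,\infty)$, then \eqref{eq:walls} for large $\sigma$ shows
  that $V_K$ is $\theta$-semistable. Thus $0\in\Delta$, and
  $\delta(V)\in\sigma_-\Delta\subset\tau\Delta$. When $|r|=1$ we have
  $I=[0,\infty)$ and the inductive hypothesis is not used, so the proof
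  is complete.
\end{proof}

\begin{example}
  Let $V_1\to V_0$ be an untwisted triple with $r_0,r_1>0$, and take
  $w=0$, $\theta_1=1$ and $\theta_0=0$. The $\theta$-semistable dimension
  vectors are the multiples of $(1,0)$, $(0,1)$ and $(1,1)$. The theorem
  says that a $\tau\theta$-semistable triple satisfies
  \[
    \frac{|r_0-r_1|}{2\max\{r_0,r_1\}}\,\tau
    \leq\mu(V_0)-\mu(V_1)\leq\tau .
  \]
  On a curve these are the bounds for the parameter given in \cite{BGG}.
\end{example}

\section{Systems of Hodge bundles}
\label{sec:hodge}

We now specialise to the quiver \eqref{eq:chain}, with $k\geq1$ and
$M_a=T$. A system of Hodge bundles $E$ is \emph{semistable} or
\emph{stable} if it is so as a $Q$-sheaf for $\alpha=0$. We write
\[
  \hh(E)=(\rk E^p)_p,\qquad \dd(E)=(\deg E^p)_p,\qquad
  \lambda=\max\{0,\mu_{\max}(\Omega)\}.
\]

The corresponding objects of linear algebra are as follows. Let $S$ be
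the polynomial ring in $n$ variables over a field containing $\CC$. By a
\emph{module} we shall always mean a finite dimensional $S$-module
$N=N^k\oplus\dots\oplus N^0$ on which the variables lower the degree by
one. Its dimension vector is denoted by $\hh(N)$. For any non-zero vector
$\hh=(h^p)$ of non-negative integers we define its \emph{mean} $m(\hh)$
and a vector $\vv(\hh)\in\RR^{k+1}$ by
\[
  m(\hh)=\frac{\sum_pp\,h^p}{\sum_ph^p},\qquad
  \vv(\hh)_p=\bigl(p-m(\hh)\bigr)h^p .
\]
We abbreviate $m(\hh(N))$ and $\vv(\hh(N))$ to $m(N)$ and $\vv(N)$. A
non-zero module is \emph{semistable} if no non-zero graded submodule has
larger mean. This is $\theta$-semistability for $\theta_p=p$. Every
module has a unique Harder--Narasimhan filtration, whose factors are
semistable with decreasing means.

\begin{remark}
  \label{rem:field}
  The dimension vectors of semistable modules do not depend on the field.
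  Indeed, by uniqueness of the Harder--Narasimhan filtration and Galois
  descent, semistability may be tested over an algebraic closure. It is
  then expressed by the emptiness of finitely many projective schemes of
  submodules. So it is unchanged by field extension, and it defines an
  open subscheme of the scheme of module structures on a graded complex
  vector space. If this subscheme has a point over some extension of
  $\CC$, then it has a complex point.
\end{remark}

\begin{definition}
  The polytope $\Delta_n(\hh)\subset\RR^{k+1}$ is the convex hull of the
  vectors $\sum_j\vv(N_j)$, where $N_1,\dots,N_l$ are semistable modules
  with $\sum_j\hh(N_j)=\hh$.
\end{definition}

\begin{theorem}
  \label{thm:polytope}
  Let $E$ be a semistable system of Hodge bundles of degree zero, and put
  $\hh=\hh(E)$ and $\dd=\dd(E)$. Then
  \[
    \dd\in\lambda\,\Delta_n(\hh).
  \]
  If, moreover, $E$ is stable and $\lambda>0$, then
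  \begin{equation}
    \label{eq:segment}
    \vv(\hh)+\tau^{-1}\bigl(\dd-\lambda\vv(\hh)\bigr)\in\Delta_n(\hh)
  \end{equation}
  for all $\tau$ sufficiently close to $\lambda$.
\end{theorem}

\begin{proof}
  Take $\theta_p=p$ and $w=\lambda\theta$. Condition \eqref{eq:potential}
  holds because $\mu_{\min}(T)=-\mu_{\max}(\Omega)\geq-\lambda$. Since
  $\deg E=0$, we have $\mu_{-w}(E)=-\lambda m(\hh)$ and so
  $\delta(E)=\dd-\lambda\vv(\hh)$.

  A basis of the generic fibre of $T$ makes $E_K$ into a module. The
  point of an admissible filtration with factors $N_j$ is
  \[
    \sum_j\bigl(m(\hh)-m(N_j)\bigr)\hh(N_j)=\sum_j\vv(N_j)-\vv(\hh).
  \]
  Hence $\Delta(E_K)\subset\Delta_n(\hh)-\vv(\hh)$, by
  Remark~\ref{rem:field}. The first assertion is now
  Theorem~\ref{thm:convexity} with $\tau=\lambda$. If $E$ is stable, then
  the inequalities \eqref{eq:walls} are strict at $\sigma=\lambda$, so
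  that theorem applies for all nearby $\tau$ as well.
\end{proof}

Let $\mathbb{V}$ be a polarised real variation of Hodge structure on
$X\setminus D$, with Hodge types $(p,k-p)$ for $0\leq p\leq k$ and with
unipotent monodromy around $D$. We refer to this as a \emph{real
variation of weight $k$}. By Schmid \cite{Sc}, the Hodge filtration
extends to a filtration of the canonical extension by subbundles, and the
graded bundle is a system of Hodge bundles $E$. The polarisation
identifies $E^0$ with the dual of $E^k$. We recall why
Theorem~\ref{thm:polytope} applies to $E$.

\begin{proposition}
  \label{prop:vhs}
  The system of Hodge bundles of a real variation is semistable of degree
  zero.
\end{proposition}

\begin{proof}
  On a curve this is a theorem of Simpson \cite{Si2}. If $H$ is ample,
  the degrees of $E$ and of a given saturated subsystem can be computed
  on a general complete intersection curve for a multiple of $H$. There
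  $E$ restricts to the system of the restricted variation, and the
  subsystem to a subsystem. The case of nef $H$ follows by passing to the
  limit.
\end{proof}

\begin{example}
  For $k=1$ we have $\vv(\hh)_1=h^0h^1/(h^0+h^1)$. This function is
  concave and homogeneous, hence superadditive. So
  Theorem~\ref{thm:polytope} gives
  $\deg E^1\leq\lambda h^0h^1/(h^0+h^1)$, that is,
  $\mu(E^1)-\mu(E^0)\leq\lambda$. This is the inequality of Viehweg and
  Zuo \cite{VZ}.
\end{example}

\section{Existence}
\label{sec:existence}

In this section we show that no linear inequality has been missed. All
modules will be over $\CC$. Let
$\mathcal{C}_n\subset\RR^{k+1}\times\RR^{k+1}$ be the closed convex cone
spanned by the vectors $(\hh(N),\vv(N))$, for $N$ a semistable module.

\begin{theorem}
  \label{thm:cone}
  Suppose that $n\geq2$, that $H$ is ample and that $\Omega$ is
  semistable of slope $\lambda>0$. Then $\mathcal{C}_n$ is the closed
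  convex cone spanned by the vectors
  \begin{equation}
    \label{eq:vector}
    \bigl(\hh(E),\,\dd(E)/\lambda\bigr),
  \end{equation}
  where $E$ runs over the semistable systems of Hodge bundles of weight
  $k$ and degree zero. Every rational point in the relative interior of
  $\mathcal{C}_n$ has a positive multiple of the form \eqref{eq:vector}.
\end{theorem}

A module cannot in general be spread out over $X$, because it is tied to
a choice of basis for $T$. We get round this with two lemmas. Let $T_0$
be a vector space of dimension $n$. Call a module $N$ over $\Sym T_0$
\emph{homogeneous} if $\mathrm{GL}(T_0)$ acts on each $N^p$, the maps
$T_0\otimes N^p\to N^{p-1}$ are equivariant, and there is a $j$ such that
$N^p$ is a polynomial representation of degree $j-p$ for every $p$.

\begin{lemma}
  \label{lem:spread}
  Under the hypotheses of the theorem, let $N$ be a homogeneous
  semistable module. Then a positive multiple of $(\hh(N),\vv(N))$ has
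  the form \eqref{eq:vector}.
\end{lemma}

\begin{proof}
  The bundles $F^p$ associated to the $N^p$ by the frame bundle of $T$
  form a system of Hodge bundles. Each $F^p$ is a direct summand of a sum
  of copies of $T^{\otimes(j-p)}$, so it is zero or semistable of slope
  $(p-j)\lambda$. By Maruyama \cite[Appendix]{Ma}, a polarised manifold
  of dimension $n\geq2$ carries slope stable bundles of every rank at
  least $n$ with any given first Chern class. Thus there is a semistable
  bundle $B$ whose slope is the rational number $(j-m(N))\lambda$.

  Put $E=F\otimes B$. Each non-zero $E^p$ is semistable of slope
  $(p-m(N))\lambda$. Hence $\deg E=0$, and \eqref{eq:vector} is $\rk B$
  times $(\hh(N),\vv(N))$. The generic fibre of $E$ is a sum of copies of
  $N\otimes K$ and is therefore semistable. So any subsystem $U$
  satisfies
  \[
    \deg U\leq\lambda\sum_p\bigl(p-m(N)\bigr)\rk U^p\leq0 . \qedhere
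  \]
\end{proof}

\begin{lemma}
  \label{lem:approx}
  The vectors $(\hh(N),\vv(N))$, for $N$ homogeneous and semistable, span
  $\mathcal{C}_n$ as a closed convex cone.
\end{lemma}

\begin{proof}
  Let $N$ be any semistable module over $\Sym\CC^n$, with dimension
  vector $(h^p)$ and mean $m$. Put $Y=\Hom(T_0,\CC^n)$. For $j\geq k$,
  let $N_j^p$ be the space of homogeneous polynomial maps $Y\to N^p$ of
  degree $j-p$. The formula
  \[
    (\xi f)(y)=y(\xi)\,f(y),\qquad \xi\in T_0,\quad y\in Y,
  \]
  makes $N_j=\bigoplus_pN_j^p$ into a homogeneous module. If $\rho_j$ is
  the dimension of the space of forms of degree $j$ on $Y$, then
  $\dim N_j^p/\rho_j\to h^p$ as $j\to\infty$.

  Evaluation at an invertible $y\in Y$ is a homomorphism from $N_j$ to
  the pull back of $N$ along $y$, which is semistable of mean $m$.
  Finitely many such evaluations are jointly injective. Hence every
  non-zero submodule of $N_j$ has mean at most $m$.

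  Let $N_{j,l}$ be the Harder--Narasimhan factors of $N_j$. The group
  $\mathrm{GL}(T_0)$ permutes the submodules of $N_j$ and preserves their
  dimension vectors, so it preserves the filtration. Thus the $N_{j,l}$
  are homogeneous and semistable, and $m(N_{j,l})\leq m$. We have
  \[
    \sum_l\vv(N_{j,l})_p=(p-m)\dim N_j^p
      +\sum_l\bigl(m-m(N_{j,l})\bigr)\dim N_{j,l}^p .
  \]
  The last sum is non-negative, and its total over all $p$ is
  $\sum_p(m-p)\dim N_j^p$, which is $o(\rho_j)$. It follows that
  \[
    \frac1{\rho_j}\sum_l\bigl(\hh(N_{j,l}),\vv(N_{j,l})\bigr)
    \lto\bigl(\hh(N),\vv(N)\bigr). \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
  Let $\mathcal{C}$ be the convex cone spanned by the vectors
  \eqref{eq:vector}. It lies in $\mathcal{C}_n$ by
  Theorem~\ref{thm:polytope}, and it is dense there by the two lemmas. A
  convex set contains the relative interior of its closure. So a point of
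  the relative interior of $\mathcal{C}_n$ is a positive combination of
  vectors \eqref{eq:vector}, which we may take to be linearly
  independent. If the point is rational, then so are the coefficients. It
  remains to clear denominators and note that a direct sum of semistable
  systems of degree zero is semistable.
\end{proof}

\section{The Arakelov inequality}
\label{sec:arakelov}

We return to the general setting of Section~\ref{sec:hodge}. Put
\[
  c_0=\frac{(k-1)n}{n+1},\qquad c=\max\{k/2,\,c_0\},\qquad
  \epsilon=(k-2)(n-1)-2,
\]
so that $2c_0-k=\epsilon/(n+1)$. We call the pairs $(k,n)=(3,2)$, $(3,3)$
and $(4,2)$ \emph{exceptional}. They are the pairs with $\epsilon=-1$ or
$\epsilon=0$.

\begin{theorem}
  \label{thm:arakelov}
  Let $E$ be a semistable system of Hodge bundles of weight $k$ and
  degree zero, with ranks $h^p$. Suppose that $(k,n)$ is not exceptional,
  or that $h^k,h^0\leq1$. Then
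  \begin{equation}
    \label{eq:arakelov}
    \deg E^k-\deg E^0\leq c\,\lambda\,(h^k+h^0).
  \end{equation}
  In particular, if $E$ comes from a real variation and $E^k\neq0$, then
  \begin{equation}
    \label{eq:arakelov-real}
    \mu(E^k)\leq c\,\lambda .
  \end{equation}
  In the remaining cases both inequalities hold with $31c/30$ in place of
  $c$.

  For every $(k,n)$, equality holds in \eqref{eq:arakelov-real} for some
  real variation with $h^k=1$ on a manifold with $D=\emptyset$ and
  $H=K_X$ ample.
\end{theorem}

The proof rests on three lemmas about modules. Write
$s_i=\binom{n+i-1}{i}$ for the dimension of the space $S_i$ of forms of
degree $i$, and put $b=\binom{n+k-1}{n}$. The first lemma is a classical
weak form of Macaulay's bound on Hilbert functions.

\begin{lemma}
  \label{lem:macaulay}
  Let $V$ be a finite dimensional vector space and let $U=\bigoplus U_i$,
  with $U_i\subset S_i\otimes V$, be an $S$-submodule of $S\otimes V$.
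  Then $\dim U_i/s_i$ is a non-decreasing function of $i$. Consequently,
  if $r_i=\dim(S_i\otimes V)/U_i$, then $r_i/s_i$ is non-increasing.
\end{lemma}

\begin{proof}
  By passing to the initial submodule we reduce to the case of a monomial
  ideal $U\subset S$. For a monomial $x^\gamma\in U_i$ and a variable
  $x_l$, give the pair $(x^\gamma,x_l)$ the weight $\gamma_l+1$. The
  total weight is $(i+n)\dim U_i$. The pairs whose product is a given
  monomial of $U_{i+1}$ have total weight at most $i+1$. Hence
  $(i+n)\dim U_i\leq(i+1)\dim U_{i+1}$, and we conclude because
  $(i+n)s_i=(i+1)s_{i+1}$.
\end{proof}

We shall use this together with summation by parts. For a real number $a$
set
\[
  P_j(a)=\sum_{i=0}^js_i(a-i)=\binom{n+j}{n}\Bigl(a-\frac{jn}{n+1}\Bigr).
\]
The second equality is seen by identifying the monomials of degree at
most $j$ in $n$ variables with those of degree $j$ in $n+1$ variables.
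Given numbers $r_0,\dots,r_{k-1}$, put $u_i=r_i/s_i$ for $i<k$ and
$u_k=0$. Then
\begin{equation}
  \label{eq:abel}
  \sum_{i=0}^{k-1}r_i(a-i)=\sum_{j=0}^{k-1}(u_j-u_{j+1})P_j(a).
\end{equation}

In the next two lemmas $N$ is a semistable module with dimension vector
$(h^p)$ and mean $m$, and $a=k-m$.

\begin{lemma}
  \label{lem:bottom}
  If $h^k>0$ and $a>c$, then
  \[
    m\,h^0\geq h^k\min\{a,\ b(a-c_0)\}>0 .
  \]
\end{lemma}

\begin{proof}
  Let $r_i$ be the dimension in degree $k-i$ of the submodule generated
  by $N^k$. Semistability gives $\sum_{i=0}^kr_i(a-i)\leq0$. The last term
  is $-mr_k$, and $r_k\leq h^0$. So $mh^0$ is at least the left hand side
  of \eqref{eq:abel}. By Lemma~\ref{lem:macaulay}, the coefficients
  $u_j-u_{j+1}$ are non-negative, and their sum is $h^k$. The increments
  $s_j(a-j)$ of the sequence $P_j(a)$ change sign at most once, from
  positive to negative. Its minimum for $0\leq j<k$ is therefore either
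  $P_0(a)=a$ or $P_{k-1}(a)=b(a-c_0)$.
\end{proof}

\begin{lemma}
  \label{lem:kappa}
  Suppose that $(k,n)$ is not exceptional. There is a constant
  $\kappa\in(0,1]$, depending only on $(k,n)$ and less than $1$ if
  $\epsilon>0$, such that
  \begin{equation}
    \label{eq:weighted}
    u\,(a-c)h^k+(m-c)h^0\leq0
    \qquad\text{for all $u\in[\kappa,\kappa^{-1}]$.}
  \end{equation}
\end{lemma}

\begin{proof}
  There is nothing to prove unless one of the two terms is positive. The
  dual module, which has $(N^{k-p})^*$ in degree $p$, is semistable of
  mean $a$. Passing to it exchanges the roles of the two terms and
  replaces $u$ by $u^{-1}$. So we may assume that $h^k>0$ and $a>c$. Then
  $m<k-c\leq c$, and $h^0>0$ by Lemma~\ref{lem:bottom}. We have to bound
  \[
    R=\frac{(a-c)h^k}{(c-m)h^0}
  \]
  by a constant $\kappa$ as in the statement.

  If $mh^0\geq ah^k$ then, since $a-c\leq c-m$, we get
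  $R\leq m/a\leq(k-c)/c$. This is at most $1$, and less than $1$ if
  $\epsilon>0$. Otherwise Lemma~\ref{lem:bottom} gives
  \[
    R\leq\frac{m(a-c)}{b(a-c_0)(c-m)} .
  \]
  If $\epsilon>0$, then $c=c_0$ and so
  \[
    R\leq\frac{m}{b(c-m)}\leq\frac{k-c}{b(2c-k)}=\frac{k+n}{b\epsilon}.
  \]
  Here $k\geq3$, $n\geq2$ and $k+n\geq7$. Thus
  $b\geq\binom{k+n-1}{2}>k+n$, and the bound is less than $1$. If
  $\epsilon<0$, then $c=k/2$ and $a-c=c-m$, so that
  \[
    R\leq\frac{m}{b(a-c_0)}\leq\frac{k}{b(k-2c_0)}
      =\frac{k(n+1)}{b|\epsilon|}.
  \]
  As $(k,n)$ is not exceptional, we have $k=1$, $k=2$ or $n=1$. The pair
  $(b,|\epsilon|)$ is then $(1,n+1)$, $(n+1,2)$ or $(k,2)$, and in each
  case the bound equals $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arakelov}]
  For a semistable module $N$ as above, $\vv(N)_k-\vv(N)_0=ah^k+mh^0$. By
  Theorem~\ref{thm:polytope}, the inequality \eqref{eq:arakelov} will
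  follow if
  \begin{equation}
    \label{eq:module-ineq}
    ah^k+mh^0\leq c\,(h^k+h^0)
  \end{equation}
  for every semistable $N$ with $\hh(N)\leq\hh(E)$. When $(k,n)$ is not
  exceptional, this is \eqref{eq:weighted} with $u=1$. For any $(k,n)$, it
  holds when $h^k=h^0$ because $a+m=k\leq2c$, and when $h^kh^0=0$ by
  Lemma~\ref{lem:bottom} and duality. This covers the case $h^k,h^0\leq1$.

  Now let $(k,n)$ be exceptional, so that $c=k/2$ and $b\geq6$. If
  \eqref{eq:module-ineq} fails then, after dualising if necessary,
  $x=a-k/2$ is positive and $\rho=h^0/h^k$ is less than $1$. Since
  $m\rho<a$, Lemma~\ref{lem:bottom} gives $m\rho\geq bx$, and hence
  $x\leq c\rho/b$. Therefore
  \[
    \frac{ah^k+mh^0}{h^k+h^0}-c=x\,\frac{1-\rho}{1+\rho}
    \leq\frac cb\cdot\frac{\rho(1-\rho)}{1+\rho}
    \leq\frac{c}{5b}\leq\frac{c}{30}.
  \]
  This proves the assertions about \eqref{eq:arakelov}. Those about
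  \eqref{eq:arakelov-real} follow from Proposition~\ref{prop:vhs}, since
  $E^0$ is dual to $E^k$.

  It remains to give examples. Let $C$ be a curve of genus at least two
  and let $X=C^n$. Then $\Omega$ is a sum of line bundles of the same
  degree $\lambda$. The uniformisation of $C$ gives a real variation of
  weight one with Hodge bundles $K_C^{1/2}$ and $K_C^{-1/2}$. The pull
  back to $X$ of its $k$th symmetric power, along a projection, has
  $h^k=1$ and $\mu(E^k)=k\lambda/2$.

  Next let $X$ be the quotient of the ball by a torsion free cocompact
  lattice in $\mathrm{SU}(n,1)$. Then $\Omega$ is semistable. The standard
  representation gives a complex variation with Hodge bundles $L$ and
  $L\otimes T$, where $L^{n+1}\cong K_X$; see \cite[\S9]{Si1}. Let
  $\mathbb{W}$ be its $(k-1)$st symmetric power, with the Hodge bundles
  placed in types $(k,0),\dots,(1,k-1)$. Then
  $\mathbb{W}\oplus\overline{\mathbb{W}}$ is a real variation of weight
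  $k$ with $E^k=L^{k-1}$. As $\deg L=n\lambda/(n+1)$, we get
  $\mu(E^k)=c_0\lambda$.
\end{proof}

\begin{example}
  \label{ex:exceptional}
  The exceptional pairs have to be excluded from \eqref{eq:arakelov}. Let
  $V$ be an irreducible representation of $\mathrm{SL}_n(\CC)$ and let $W$
  be a quotient representation of $S_k\otimes V$. Define a module by
  $N^{k-i}=S_i\otimes V$ for $i<k$, and $N^0=W$. We make the following
  choices.
  \[
  \begin{array}{c|c|c|c|c|c}
    (k,n) & V & W & (h^k,\dots,h^0) & m(N) & m' \\ \hline
    (3,2) & S_4   & S_3 & (5,10,15,4)    & 25/17   & 7/5 \\
    (3,3) & S_3^* & \CC & (10,30,60,1)   & 150/101 & 4/3 \\
    (4,2) & S_4^* & \CC & (5,10,15,20,1) & 100/51  & 16/9
  \end{array}
  \]
  Here $m'=k-\sum_{0<i<k}is_i/\sum_{0<i<k}s_i$. By
  Lemma~\ref{lem:macaulay}, a submodule which is zero in degree $k$ has
  mean at most $m'$, and $m'<m(N)$. The first step of the
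  Harder--Narasimhan filtration is therefore non-zero in degree $k$.
  Being invariant under $\mathrm{SL}_n(\CC)$, it contains $N^k$, which
  generates $N$. So $N$ is semistable. In each case $m(N)<k/2$ and
  $h^k>h^0$, which means that \eqref{eq:module-ineq} fails. Hence
  \eqref{eq:arakelov} fails for some semistable system on every $X$ as in
  Theorem~\ref{thm:cone}.
\end{example}

\section{Ball quotients}
\label{sec:equality}

When $c>k/2$, the example that attains the bound lives on a ball
quotient. We show here that this is forced. Assume that $D=\emptyset$ and
that $H=K_X$ is ample. Then $X$ has a K\"ahler--Einstein metric
\cite{Ya}, so $\Omega$ is semistable and $\lambda=K_X^n/n$.

For a bundle $B$ of rank $r$ on $X$, where $n\geq2$, put
\[
  \disc(B)=r^{-2}\bigl(2r\,c_2(B)-(r-1)c_1(B)^2\bigr)\cdot K_X^{n-2}.
\]
This is additive under tensor products, and $\disc(\Sym^jB)$ is a
positive multiple of $\disc(B)$ for $j\geq1$. Bogomolov's inequality says
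that $\disc(B)\geq0$ if $B$ is semistable. Yau's theorem \cite{Ya} says
that $\disc(\OO_X\oplus T)\geq0$, with equality only if the universal
cover of $X$ is the ball. Finally, the system of a variation on $X$ is a
direct sum of stable systems whose rational Chern classes vanish
\cite{Si1}.

\begin{theorem}
  \label{thm:equality}
  Let $X$ be a projective manifold of dimension $n$ with $H=K_X$ ample,
  and suppose that $(k-2)(n-1)>2$. Let $E$ be the system of Hodge bundles
  of a real variation of weight $k$ on $X$, with $E^k\neq0$. Then
  \[
    \mu(E^k)\leq\frac{k-1}{n+1}\,K_X^n .
  \]
  If equality holds, then the universal cover of $X$ is the ball, and $E$
  has a direct summand isomorphic to
  $E^k\otimes\Sym^{k-1}(\OO_X\oplus T)$.
\end{theorem}

\begin{proof}
  The inequality is \eqref{eq:arakelov-real}, with $c=c_0>k/2$. Suppose
  that it is an equality. Let $\kappa<1$ be as in Lemma~\ref{lem:kappa}
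  and, for $u\in[\kappa,\kappa^{-1}]$, consider the linear form
  \[
    \ell_u(\hh,y)=u\,(y_k-ch^k)-y_0-ch^0 .
  \]
  By that lemma, $\ell_u(\hh,y)\leq0$ for all $y\in\Delta_n(\hh)$. Our
  assumption gives $\ell_u(\hh(E),\dd(E)/\lambda)=0$ for all $u$. By
  Theorem~\ref{thm:polytope}, the same is then true for each stable
  summand of $E$.

  Let $F$ be a stable summand with $F^k\neq0$, and write $\hh$, $\dd$ and
  $m$ for its ranks, degrees and mean. The vanishing of
  $\ell_u(\hh,\dd/\lambda)$ for all $u$ shows that $\mu(F^k)=c\lambda$.
  We claim that $F^0=0$. Evaluate $\ell_u(\hh,\cdot)$ at the point
  \eqref{eq:segment}. The result is an affine function of $\tau^{-1}$
  which is non-positive near $\tau=\lambda$ and vanishes there. It is
  therefore identically zero, and so
  \[
    0=\ell_u\bigl(\hh,\vv(\hh)\bigr)=u\,(k-m-c)h^k+(m-c)h^0
  \]
  for all $u$. Since $h^k>0$, we find $m=k-c$. This is different from
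  $c$, so $h^0=0$, as claimed.

  Let $A$ be the maximal destabilising subsheaf of $F^k$ and let
  $G\subset F$ be the subsystem that it generates. The sheaf $G^{k-i}$ is
  a torsion free quotient of $\Sym^iT\otimes A$, of rank $r_i$, say. Using
  $F^0=0$ and \eqref{eq:abel} we obtain
  \[
    0\geq\deg G\geq\sum_{i=0}^{k-1}r_i\bigl(\mu(A)-i\lambda\bigr)
    \geq\lambda\sum_{j=0}^{k-1}(u_j-u_{j+1})P_j(c).
  \]
  The coefficients $u_j-u_{j+1}$ are non-negative by
  Lemma~\ref{lem:macaulay}, while $P_j(c)>0$ for $j<k-1$ and
  $P_{k-1}(c)=0$. So equality holds throughout. Thus $\mu(A)=c\lambda$,
  which means that $A=F^k$ is semistable, and $r_i=s_ir_0$ for all $i<k$.
  Moreover $\deg G=0$, so $G$ has the same rank as $F$, by stability. The
  map
  \[
    F^k\otimes\Sym^{k-1}(\OO_X\oplus T)
    =\bigoplus_{i=0}^{k-1}\Sym^iT\otimes F^k\lto F
  \]
  is therefore an injection between bundles of the same rank and degree,
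  and hence an isomorphism. Summing over all such $F$ gives the required
  summand of $E$.

  Since the Chern classes of $F$ vanish,
  \[
    0=\disc(F)=\disc(F^k)+\disc\bigl(\Sym^{k-1}(\OO_X\oplus T)\bigr).
  \]
  Both terms on the right are non-negative. Hence
  $\disc(\OO_X\oplus T)=0$, and $X$ is a ball quotient.
\end{proof}

\end{document}
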